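# Fourier's law and the heat equation for the Gaspard–Gilbert energy exchange models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaspard and Gilbert proposed to derive Fourier's law for a chain of locally confined hard balls in two steps: reduce the mechanics to a Markov process of energy exchanges, then derive the macroscopic law from that process. We carry out the second step. For arbitrary bath temperatures, the nonequilibrium steady state obeys Fourier's law with the Green–Kubo conductivity $\kappa\sqrt T$ and is in local equilibrium. For the isolated chain we prove the hydrodynamic limit to the nonlinear heat equation. The models are non-gradient, and their rates are neither bounded nor bounded below. We avoid the need for high energy moments by working with an entropy flux instead of the energy current.

## 1. Introduction

### 1.1 The models

Fix $a\ge1$ and $0<m<1$. Put
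$$\lambda(dx)=\frac{x^{a-1}dx}{\Gamma(a)},\qquad \rho_T(x)=T^{-a}e^{-x/T},\qquad \nu_T=\rho_T\lambda .$$
Thus $\nu_T$ is the Gibbs law of one energy at temperature $T$. Let $b$ be the Beta$(a,a)$ density.

Site $i$ carries an energy $\eta_i>0$, and bond $i$ joins sites $i$ and $i+1$. Write $s_i=\eta_i+\eta_{i+1}$. A collision at bond $i$ changes $\eta$ to $\eta'$, where $(\eta_i',\eta_{i+1}')=(qs_i,(1-q)s_i)$. It occurs at rate
$$K_i(\eta,d\eta')=s_i^m\,W(\eta_i/s_i,q)\,dq,\qquad 0<q<1,$$
and moves the energy $\Delta_i=\eta_i-\eta_i'$ to the right. We assume:

- **(H1)** $b(p)W(p,q)=b(q)W(q,p)$.
- **(H2)** $W(p,q)\ge c\,b(q)$ for some $c>0$.
- **(H3)** $\sup_p\int_0^1W(p,q)^{r}dq<\infty$ for some $r>1$.

The main examples have $m=1/2$. Let $\alpha=\min\{p,q,1-p,1-q\}$. The first two kernels are taken from [S2].

1. *Gaspard–Gilbert hard discs* [GG1]. Here $a=1$ and
$$W=\sqrt{2/\pi^3}\int_0^{\pi/2}\big(|1-p-q|+\alpha\cos^2\vartheta\big)^{-1/2}d\vartheta .$$
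This is symmetric, and $c\le W\le C|1-p-q|^{-1/2}$.
2. *Gaspard–Gilbert hard spheres* [GG2]. Here $a=3/2$ and $W=\sqrt{\pi\alpha/(8p(1-p))}$. The hypotheses hold because $p(1-p)q(1-q)\le\alpha\le2p(1-p)$.
3. *Random halves at rate $\sqrt{\eta_i+\eta_{i+1}}$.* Here $a=1$ and $W=1$.

Write $\nabla_iF=F(\eta')-F(\eta)$ for a collision at bond $i$, and $L_iF=\int\nabla_iF\,K_i(\eta,d\eta')$. Let $\tau_j$ be translation by $j$ sites, and let $\nu$ be the product of copies of $\nu_1$. The Green–Kubo conductivity at temperature $T$ is $\kappa T^m$, where, in variational form [S2],
$$\kappa=\inf_F\ \frac12\int\Big(\Delta_0+\sum_{j\in\mathbb Z}\nabla_0\tau_jF\Big)^2\,\nu(d\eta)K_0(\eta,d\eta').\tag{1.1}$$
The infimum is over bounded local functions. We will see that $0<\kappa<\infty$.

### 1.2 Results

The *open chain* has sites $1,\dots,N-1$ and bonds $0,\dots,N-1$. Its end sites collide with fresh bath particles, so its generator is
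$$\mathcal LF=\iint\sum_{i=0}^{N-1}L_iF\ \nu_{T_L}(d\eta_0)\,\nu_{T_R}(d\eta_N).$$
It has a unique stationary law $\mu_N$ (Lemma 4). Let $J_N$ be the stationary mean energy crossing a bond per unit time.

**Theorem 1 (Fourier's law).** *Let $T_L\ge T_R>0$ be arbitrary, and put*
$$T(x)=\big((1-x)T_L^{1+m}+xT_R^{1+m}\big)^{1/(1+m)}.$$

*(a) The current satisfies*
$$\lim_{N\to\infty}NJ_N=-\kappa\,T(x)^m\,T'(x)=\frac{\kappa}{1+m}\big(T_L^{1+m}-T_R^{1+m}\big).$$

*(b) Local equilibrium holds uniformly along the chain. For every $n$,*
$$\max_{0\le k<N-n}\Big\|\operatorname{Law}_{\mu_N}(\eta_{k+1},\dots,\eta_{k+n})-\nu_{T(k/N)}^{\otimes n}\Big\|_{TV}\longrightarrow0 .$$

The *closed chain* has sites $0,\dots,N$ and generator $N^2\sum_{i=0}^{N-1}L_i$. Let $\mu^N_t$ be its law at time $t$, and let $H(\cdot\,|\,\cdot)$ denote relative entropy.

**Theorem 2 (heat equation).** *Let $T\in C^{1,2}([0,t_*]\times[0,1])$ be a positive solution of*
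$$a\,\partial_tT=\partial_x(\kappa T^m\partial_xT),\qquad \partial_xT(t,0)=\partial_xT(t,1)=0,\tag{1.2}$$
*and let $\nu^N_t=\bigotimes_{k=0}^N\nu_{T(t,k/N)}$. If $H(\mu_0^N|\nu_0^N)=o(N)$, then $H(\mu_t^N|\nu_t^N)=o(N)$ for every $t\le t_*$.*

By the entropy inequality, it follows that $\frac1N\sum_k\varphi(k/N)\eta_k(t)\to a\int_0^1\varphi(x)T(t,x)\,dx$ in $L^1$ for continuous $\varphi$.

### 1.3 Previous work

Kipnis, Marchioro and Presutti [KMP] proved Fourier's law for constant rates, using duality. Feng, Iscoe and Seppäläinen [FIS] obtained a hydrodynamic limit for special kernels of gradient type. For a non-gradient lattice gas with bounded occupation numbers, Kipnis, Landim and Olla [KLO] proved Fick's law by Varadhan's method [V]. For related non-gradient models with unbounded energies, equilibrium fluctuations are known [He, OS].

For energy-dependent rates of billiard type, the following was known.

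- Ergodicity at fixed $N$ was studied by Li and Young [LY] and by Li [L1]. The latter paper was our starting point.
- Li [L2] derived a discrete heat equation at fixed $N$, as the number of particles per cell tends to infinity.
- A spectral gap of order $N^{-2}$ was proved by Grigo, Khanin and Szász [GKS] for rates bounded below, and by Sasada [S1] for the Gaspard–Gilbert rates.
- Sasada [S2] showed that these models are non-gradient and that (1.1) is strictly below its static part. For spheres, (1.1) was evaluated numerically in [GG3].

Gaspard and Gilbert conjectured the macroscopic law, and the survey [BGST] describes its derivation as an open challenge. To our knowledge, Theorems 1 and 2 are new for each of the three examples.

We do not derive the Markov process from the billiard. The rate $\sqrt{\min(\eta_i,\eta_{i+1})}$ of [L1] violates detailed balance (H1) and is not covered. The rare-interaction rate $\sqrt{\eta_i+\eta_{i+1}}$ discussed there is Example 3. In the steady state, we do not claim convergence of energy moments of order above $m$.

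### 1.4 Method

The usual treatment of the energy current needs moments of order $2+m$, whereas relative entropy bounds control only the first moment. We study instead the flux of Shannon entropy out of the block $[0,k]$. Proposition 9 identifies it as "heat current divided by temperature", using only moments of order $m$. Energy conservation is then needed only globally.

Entropy balances for marginals go back to Holley and Stroock [HS] and Fritz [Fr]. Combining a local entropy inequality with global energy conservation, through a temperature-weighted relative entropy, is an idea from continuum thermodynamics [D, FN]. We use it to modify Yau's method [Y]. Section 3 proves a version of Varadhan's decomposition [V]. Apart from textbook facts, the only result we import is Sasada's spectral gap.

## 2. Preliminaries

We also write $\lambda$ for products of $\lambda$. Brackets $\langle\cdot\rangle$ denote expectation under $\nu$. By (H1), the measures $\lambda K_i$ and $\nu K_i$ are symmetric in $(\eta,\eta')$. By (H2) and (H3), the total rate of bond $i$ is comparable to $s_i^m$.

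For an interval $B$, write $S_B=\sum_{k\in B}\eta_k$, and write $i\subset B$ if both ends of bond $i$ lie in $B$. A *shell* of $B$ is obtained by fixing $S_B$ and the energies outside $B$. It carries the probability induced by $\lambda$, or equivalently by $\nu$, under which $\eta_B/S_B$ is Dirichlet$(a,\dots,a)$.

Sasada [S1, Theorem 1] proved that if the two-site spectral gap at mean energy $e$ is at least $ce^m$, then the $n$-site gap is at least $c'e^m/n^2$. Apply this to $W(p,q)=b(q)$ and use (H2). On every shell of an interval of $n\ge2$ sites we get
$$(S_B/n)^m\operatorname{Var}_{\rm shell}F\le Cn^2\sum_{i\subset B}E_{\rm shell}\int(\nabla_iF)^2K_i(\eta,d\eta').\tag{2.1}$$

**Lemma 3.** *Suppose $V=V(\eta_B)$ has mean zero on every shell and $|V|\le CS_B^m$. Then $L_Bv=V$, where $L_B=\sum_{i\subset B}L_i$, has a bounded solution.*

*Proof.* Let $n=|B|$, and first take $S_B=1$. Consider the following collisions within unit time.

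1. Starting at a most energetic site, pass at least half of each pooled energy to the left, until the first site is reached.
2. Sweep to the right, leaving behind a fraction at most $1/(2n)$ at each collision. The last site then has energy at least $1/2$.
3. Sweep to the left, leaving behind an amount in $[\frac1{8n},\frac1{4n}]$ at each collision.

All pooled energies are bounded below, and all rates are bounded above. By (H2), the time-one kernel therefore dominates a fixed nonzero measure. Doeblin's theorem and scaling give $|e^{tL_B}V|\le CS_B^me^{-ctS_B^m}$ on every shell. Take $v=-\int_0^\infty e^{tL_B}V\,dt$. ∎

**Lemma 4.** *The open chain does not explode and has a unique stationary law. This law is absolutely continuous and has finite second moments.*

*Proof.* Constants here may depend on $N$. Let $S$ be the total energy. Choose $\Lambda=C(1+S)^m$ at least twice the total jump rate. The process is the Markov chain $\Pi=1+\Lambda^{-1}\mathcal L$, run with exponential holding times of rate $\Lambda$.

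The energy gained in one step is at most that of a bath particle, and has uniformly bounded second moment. Suppose $S\ge1$ and site $i$ is most energetic. With probability bounded below, bonds $i,\dots,N-1$ fire in order with $q\le1/2$ and $\eta_N\le1$, and the chain idles for the rest of $N$ steps. This removes energy at least $2^{-N}S/N-1$. Hence $\Pi^NS^2\le(1-c)S^2+C$.

Next suppose $S\le A$. Fire bond $0$ with $\eta_0\in[6N,7N]$ and $q\le1/2$. Then fire bonds $1,\dots,N-1$ in order, with $\eta_N\le1$, leaving an amount in $[1,2]$ at each site. The pooled energies lie in $[3,A+8N]$. By (H2), $\Pi^N(\eta,\cdot)$ dominates $c_A$ times Lebesgue measure on $[1,2]^{N-1}$.

By Harris' theorem [MT], $\Pi$ is positive Harris recurrent, and its invariant probability $\pi$ integrates $S^2$. Recurrence excludes explosion, and the unique stationary law is proportional to $\Lambda^{-1}\pi$. Since $\Pi$ preserves absolute continuity, the absolutely continuous part of $\pi$ is invariant. This part is nonzero by the minorization, so it equals $\pi$. ∎

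## 3. Decomposition of the current at equilibrium

A *form* at bond $i$ is an antisymmetric function $\omega(\eta,\eta')$ of a collision at that bond. Put
$$(\omega,\xi)=\tfrac12\int\omega\,\xi\,d(\nu K_i),\qquad \operatorname{div}\omega=\int\omega\,K_i(\eta,d\eta').$$
Symmetry of $\nu K_i$ gives
$$(\omega,\nabla_iF)=-\langle F\operatorname{div}\omega\rangle,\qquad\|\nabla_iF\|^2\le C\langle s_i^mF^2\rangle.\tag{3.1}$$
Let $\mathcal H$ be the Hilbert space of square-integrable forms at bond $0$ of $\mathbb Z$, and write $\Delta=\Delta_0$.

A *flow* is a finite family $(\omega_i)$ of bounded local forms, with $\omega_i$ at bond $i$. Its *resultant* is $\sum_i\tau_{-i}\omega_i\in\mathcal H$. The flow is a *gradient* if $\omega_i=\nabla_iF$ for all $i$, with $F$ bounded and local. It is a *cycle* if $\sum_i\operatorname{div}\omega_i=0$.

Let $\mathcal E$ and $\mathcal Z$ be the closures of the resultants of gradients and of cycles, respectively. Pairing a cycle with the gradients of $\sum_{|j|\le n}\tau_jF$ and $\sum_{|j|\le n}j\eta_j$, for large $n$, shows that $\mathcal Z\perp\mathcal E$ and $\mathcal Z\perp\Delta$. Let $\omega_*$ be the projection of $\Delta$ onto $\mathcal E^\perp$. Then $\kappa=\|\omega_*\|^2$.

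For $z>0$, with $p=\eta_0/s_0$, define
$$\gamma_z=s_0^{z-m}\,\frac{b(q)}{W(p,q)}\big(\phi_z(p)-\phi_z(q)\big),\qquad\phi_z(p)=\frac{p^z-(1-p)^z}{z\langle\eta_0^z\rangle}.$$
By (H1) and (H2), this is a form with $|\gamma_z|\le Cs_0^{z-m}$. Moreover
$$\operatorname{div}\gamma_z=\frac{\eta_0^z-\eta_1^z}{z\langle\eta_0^z\rangle},\qquad\gamma_z\perp\mathcal E,\qquad(\gamma_z,\omega_*)=(\gamma_z,\Delta)=1.\tag{3.2}$$
The orthogonality follows from (3.1) by telescoping. The last identity uses $\Delta=-\nabla_0\eta_0$ and $\langle\eta_0^{1+z}\rangle=(a+z)\langle\eta_0^z\rangle$. In particular, $0<\|\gamma_z\|^{-2}\le\kappa\le\|\Delta\|^2<\infty$.

**Proposition 5.** *We have $\mathcal H=\mathcal E\oplus\mathcal Z\oplus\mathbb R\omega_*$. Consequently $\Delta-\kappa\gamma_m\in\mathcal E\oplus\mathcal Z$.*

*Proof.* The second assertion follows from the first because $(\Delta-\kappa\gamma_m,\omega_*)=0$. For the first, let $\xi$ be orthogonal to $\mathcal E$, $\mathcal Z$ and $\Delta$, and put $\xi_i=\tau_i\xi$. We show that $\xi=0$.

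*Step 1: potentials.* For each finite interval $B$ there is a function $U_B(\eta_B)$, with mean zero on every shell, such that
$$\nabla_iU_B=\langle\xi_i\,|\,\eta_B\rangle\qquad(i\subset B).$$
On the right, the energies outside $B$ are integrated out.

To see this, consider the Hilbert space of families $(\omega_i)_{i\subset B}$ of square-integrable forms depending only on the sites in $B$. By (2.1), the families $\nabla U=(\nabla_iU)_{i\subset B}$ with $\langle S_B^mU^2\rangle<\infty$ form a closed subspace. Write $(\langle\xi_i|\eta_B\rangle)_i=\nabla U_B+\zeta$, with $\zeta$ orthogonal to this subspace.

For a bounded family $\omega$, Lemma 3 gives a bounded $v$ such that $\omega-\nabla v$ is a cycle. This cycle is orthogonal to $\nabla U_B$ by (3.1), and to $(\langle\xi_i|\eta_B\rangle)_i$ because $\xi\perp\mathcal Z$. Hence $(\zeta,\omega)=(\zeta,\omega-\nabla v)=0$, and $\zeta=0$.

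*Step 2: one energy and a sum.* Let $S$ be a sum of $\ell\ge2$ energies, one of which is $y$. Let $\mathsf L_j$ be the orthonormal Laguerre polynomials for the law of $y$. If $R=R(S)$ has mean zero, then
$$\big\langle(1+y)\langle R|y\rangle^2\big\rangle\le\frac C\ell\langle R^2\rangle,\qquad\langle R\,\mathsf L_j(y)\rangle^2\le\frac2{\ell^2}\langle R^2\rangle\quad(j\ge2).\tag{3.3}$$

Indeed, $\langle S^j|y\rangle$ is a monic polynomial of degree $j$, and
$$\langle y^j|S\rangle=\beta_j^2S^j,\qquad\beta_j^2=\prod_{i=0}^{j-1}\frac{a+i}{\ell a+i}.$$
These two conditional expectations are adjoint operators. So $\langle\,\cdot\,|y\rangle$ maps the $j$th orthonormal polynomial of $S$ to $\beta_j\mathsf L_j$. We have $\beta_j^2\le\frac{a+1}{\ell(a+j)}$ for $j\ge1$, and $\beta_j^2\le2/\ell^2$ for $j\ge2$. The three-term recurrence gives $\langle y(\sum c_j\mathsf L_j)^2\rangle\le C\sum(1+j)c_j^2$. This proves (3.3). Its second bound is also trivially true for $\ell=1$.

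*Step 3: a boundary estimate.* Let $n$ be a power of $2$ and $B=[-3n,3n]$. By (2.1), $\langle(S_B/n)^mU_B^2\rangle\le Cn^3$. By Jensen's inequality, any average $Y$ of energies satisfies
$$\langle Y^{-m}\rangle\le\langle\eta_0^{-m}\rangle<\infty.\tag{3.4}$$
Conditional Cauchy–Schwarz therefore shows that $U=\langle U_B|\eta_{[-2n,2n]}\rangle$ satisfies $\langle U^2\rangle\le Cn^3$. Set
$$F=\langle U|\eta_{[-n,n]}\rangle,\qquad y=\eta_n,\qquad\mathcal G=\sigma(\eta_{-n},\dots,\eta_{n-1}),\qquad d_n=F-\langle F|\mathcal G\rangle .$$

For $\ell=1,2,4,\dots,n$, let $S_\ell=\eta_n+\dots+\eta_{n+\ell-1}$ and $\Phi_\ell=\langle U|\mathcal G,S_\ell\rangle$. Put
$$R_\ell=\Phi_\ell-\langle\Phi_{2\ell}|\mathcal G,S_\ell\rangle\quad(\ell<n),\qquad R_n=\Phi_n-\langle U|\mathcal G\rangle .$$
Then $\langle R_\ell|\mathcal G\rangle=0$. Since $(y,S_\ell,S_{2\ell})$ is a Markov chain, telescoping gives $d_n=\sum_\ell\langle R_\ell|\mathcal G,y\rangle$.

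For $\ell<n$, put $U_{2\ell}=\langle U|\eta_{[-n,n+2\ell-1]}\rangle$. Its gradients at the bonds of $[n,n+2\ell-1]$ have norm at most $\|\xi\|$, and its shell average over that interval is $\Phi_{2\ell}$. So (2.1) gives
$$\big\langle(S_{2\ell}/\ell)^m(U_{2\ell}-\Phi_{2\ell})^2\big\rangle\le C\ell^3 .$$
Also $R_\ell=\langle U_{2\ell}-\Phi_{2\ell}|\mathcal G,S_\ell\rangle$, and (3.4) gives $\langle(S_{2\ell}/\ell)^{-m}|S_\ell\rangle\le C/(1+(S_\ell/\ell)^m)$. By conditional Cauchy–Schwarz,
$$\big\langle(1+(S_\ell/\ell)^m)R_\ell^2\big\rangle\le C\ell^3\qquad(\ell<n).$$
In addition, $\langle R_n^2\rangle\le Cn^3$.

Use this bound directly for $\ell=1$, and apply (3.3) conditionally on $\mathcal G$ for $\ell\ge2$. Summing over the dyadic scales gives
$$\langle(1+y^m)d_n^2\rangle^{1/2}\le Cn,\qquad\big\langle\langle d_n\mathsf L_j(y)|\mathcal G\rangle^2\big\rangle^{1/2}\le C\sqrt n\quad(j\ge2).\tag{3.5}$$

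*Step 4: conclusion.* Let $d$ be any weak limit point of $\tau_{-n}d_n/n$ in $L^2((1+\eta_0^m)\nu)$. By (3.5) and $\langle d_n|\mathcal G\rangle=0$, we have $d=c\cdot(\eta_0-a)$, where $c$ is a function of $(\eta_j)_{j<0}$.

For fixed $i\le-2$ and large $n$, we have $\|\nabla_i\tau_{-n}d_n\|\le\|\xi\|$. Testing against bounded forms gives $\nabla_id=0$. Since $W>0$, the function $c$ depends on $(\eta_i,\eta_{i+1})$ only through their sum. So $c$ is invariant under finite permutations, and is constant by the Hewitt–Savage law.

On functions of $(\eta_j)_{j\le0}$, the operator $\nabla_0$ is bounded from $L^2((1+\eta_0^m)\nu)$ to $\mathcal H$. Also $\nabla_nF=\nabla_nd_n$. Hence every limit point of $(\xi_n,\nabla_nF)/n$ has the form $-c(\xi,\Delta)=0$. The reflected argument gives $(\xi_{-n-1},\nabla_{-n-1}F)=o(n)$.

Since $\xi\perp\mathcal E$, truncating $F$ and using dominated convergence gives $\sum_i(\xi_i,\nabla_iF)=0$. Therefore
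$$\sum_{i=-n}^{n-1}\big\|\langle\xi_i|\eta_{[-n,n]}\rangle\big\|^2=o(n).$$
By martingale convergence, the left side is $2n\|\xi\|^2+o(n)$. Thus $\xi=0$. ∎

Call a function or form *admissible* if it is bounded, local, and unchanged when all energies are multiplied by the same constant.

**Lemma 6.** *Admissible forms are dense in $\mathcal H$. Resultants of gradients of admissible functions are dense in $\mathcal E$. Resultants of cycles of admissible forms are dense in $\mathcal Z$.*

*Proof.* Let $X$ be a bounded local function, form or flow. For large $\ell$, put $\hat T=S_{[\ell,2\ell-1]}/(a\ell)$, and let $X^\ell$ be $X$ evaluated at the energies divided by $\hat T$. Then $X^\ell$ is admissible. The variable $\hat T$ is independent of the arguments of $X$ and tends to $1$ in probability. Dilations are continuous in measure, so $X^\ell\to X$ boundedly in measure.

This proves the first claim. Cycles remain cycles because $\operatorname{div}\omega^\ell(\eta)=\hat T^m(\operatorname{div}\omega)(\eta/\hat T)$.

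For a function $F$, the gradient $\nabla_iF^\ell$ vanishes unless bond $i$ meets the support of $F$ or $i\in\{\ell-1,2\ell-1\}$. The number of such bonds is bounded. By (3.1), $\sup_i\|\nabla_i(F^\ell-F)\|\to0$. ∎

## 4. Entropy production and entropy flux

In this section, $\mu$ is any absolutely continuous law of $(\eta_0,\dots,\eta_N)$ with finite moments of order $m$, and $\mathbb E$ is its expectation. No constant depends on $\mu$, $N$ or $k$.

Let $f_k$ be the density of $(\eta_0,\dots,\eta_k)$ with respect to $\lambda$, and let $Q_i=\mu K_i$. For $i<k$, the entropy production of this marginal at bond $i$ is
$$I_i^k=\tfrac12\int\nabla_if_k\,\nabla_i\log f_k\,d(\lambda K_i)=-\int\nabla_i\log f_k\,dQ_i\in[0,\infty].$$
The positive part of $\nabla_i\log f_k$ is $Q_i$-integrable because $\log^+x\le x$. Put $P_k=\sum_{i<k}I_i^k$. The *entropy flux* through bond $k$ is
$$\Psi_k=\int u_k\,dQ_k,\qquad u_k=\nabla_k\log f_k .$$

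The next bound needs no regularity of $\mu$.

**Lemma 7.** *There is $\delta>0$ such that $\int e^{\delta u_k}dQ_k\le C\,\mathbb Es_k^m$.*

*Proof.* Write $x=\eta_k$, $x'=qs_k$ and $G=q^a/W$. Then
$$G\,K_k=s_k^{m-1-a}\,x'^a\,\mathbf 1_{x'<s_k}\,dx'\le\max(x,x')^{m-1-a}\,x'^a\,dx'.$$
The right side does not involve $\eta_{k+1}$. After integrating out the sites beyond $k$, the density $f_k(\eta_{<k},x)$ cancels the denominator of $e^{u_k}$. Since $m<1$,
$$\int_0^\infty\max(x,x')^{m-1-a}x^{a-1}dx=Cx'^{\,m-1}.$$
Therefore
$$\int e^{u_k}G\,dQ_k\le C\int f_k(\eta_{<k},x')\,x'^{\,m}\,\lambda(d\eta_{<k})\lambda(dx')=C\,\mathbb E\eta_k^m .$$
By (H3) and Hölder's inequality, $\int G^{-\delta/(1-\delta)}dQ_k\le C\,\mathbb Es_k^m$ for small $\delta$. Now apply Hölder's inequality to $e^{\delta u_k}=(e^{u_k}G)^\delta G^{-\delta}$. ∎

For the rest of this section assume $P_N<\infty$. By convexity, $I_i^k$ is nondecreasing in $k$. With the convention $I_k^k=0$, set
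$$\sigma_k=P_{k+1}-P_k=\sum_{i\le k}(I_i^{k+1}-I_i^k).$$
Every summand is nonnegative. Hence, for weights $\varphi_k\ge0$,
$$\sum_{j\le i<l}I_i^l\le\sum_{j\le i<l}\sigma_i,\qquad\sum_k\varphi_k\sigma_k\ge\sum_{i\le N-r}\Big(\min_{i\le k<i+r}\varphi_k\Big)I_i^{i+r}.\tag{4.1}$$

Let $i<k$, and let $w$ be a function of a collision at bond $i$ that depends on sites $\le k$, with $|w|$ symmetric. The inequality $(x-y)^2\le\frac12(x+y)(x-y)\log(x/y)$ and Cauchy–Schwarz give
$$\tfrac12\int|w|\,|\nabla_if_k|\,d(\lambda K_i)\le\Big(I_i^k\cdot\tfrac12\int w^2dQ_i\Big)^{1/2}.\tag{4.2}$$

For a form $\omega$ at bond $0$ depending on sites in $[-r,r]$, define
$$j_k(\omega)=\int\tau_k\omega\,dQ_k,\qquad M_k(\omega)=\tfrac12\int(\tau_k\omega)^2dQ_k,$$
whenever the translate fits in the chain. Antisymmetry and (4.2) give
$$j_k(\omega)^2\le I_k^{k+r}M_k(\omega),\qquad\text{hence}\qquad N^2I_k^{k+r}\ge2Nj_k(\omega)-M_k(\omega).\tag{4.3}$$

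Finally, put
$$g_k=\frac{\mathbb E\eta_k^m}{\langle\eta_0^m\rangle},\qquad h_k=\frac{\mathbb E\eta_k^{m/2}}{\langle\eta_0^{m/2}\rangle}.$$
By (3.2), $j_k(\gamma_m)=(g_k-g_{k+1})/m$ and $j_k(\gamma_{m/2})=2(h_k-h_{k+1})/m$. We also have $M_k(\gamma_m)\le C(g_k+g_{k+1})$ and $M_k(\gamma_{m/2})\le C$. So (4.3) gives, for $0\le k<N$,
$$|\sqrt{g_k}-\sqrt{g_{k+1}}|+|h_k-h_{k+1}|\le C\sqrt{\sigma_k},\qquad\mathbb Es_k^m\le C(g_k+\sigma_k).\tag{4.4}$$

**Lemma 8.** *Let $k\in B=[j,l]\subset[0,N]$ with $j<l$, and put $D=\sum_{j\le i<l}\sigma_i$. Let $\bar f$ be the average of $f_l$ over the shells of $B$. With constants depending on $|B|$,*
$$\int S_B^m|f_l-\bar f|\,d\lambda\le C(\sqrt{g_kD}+D),\qquad\int S_B^{m/2}|f_l-\bar f|\,d\lambda\le C\sqrt D .$$
*Let $V=V(\eta_B)$ be bounded on $\{S_B=1\}$. If $V$ is homogeneous of degree $m$, respectively $m/2$, then*
$$|\mathbb EV-\langle V\rangle g_k|\le C_V(\sqrt{g_kD}+D),\qquad\text{respectively}\qquad|\mathbb EV-\langle V\rangle h_k|\le C_V\sqrt D .$$

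*Proof.* Since $(\sqrt x-\sqrt y)^2\le\frac14(x-y)\log(x/y)$, (2.1) and (4.1) give $\int S_B^m\operatorname{Var}_{\rm shell}(\sqrt{f_l})\,d\lambda\le CD$. On each shell, $E_{\rm shell}|f_l-\bar f|\le(8\bar f\operatorname{Var}_{\rm shell}\sqrt{f_l})^{1/2}$. Thus, for $z\in\{m,m/2\}$,
$$\int S_B^z|f_l-\bar f|\,d\lambda\le C\big(D\,\mathbb ES_B^{2z-m}\big)^{1/2}.$$
If $V$ has degree $z$, then $\int V\bar f\,d\lambda=\langle V\rangle G_z$, where $G_z=\mathbb ES_B^z/\langle S_B^z\rangle$.

Taking $V=\eta_k^z$ gives $|g_k-G_m|\le C\sqrt{G_mD}$ and $|h_k-G_{m/2}|\le C\sqrt D$. In particular, $G_m\le2g_k+CD$. All the claims follow. ∎

We now come to the key estimate.

**Proposition 9.** *(a) For $0\le k<N$, the function $u_k$ is $Q_k$-integrable and $|\Psi_k|\le C(\sqrt{g_k\sigma_k}+\sigma_k)$.*

*(b) For every $\varepsilon>0$ there are $\ell$, $C_\varepsilon$ and an admissible form $\omega$ with $\|\omega-\Delta\|\le\varepsilon$, all independent of $\mu$ and $N$, such that*
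$$|\Psi_k-j_k(\omega)|\le\varepsilon\sqrt{g_k\sigma_k}+C_\varepsilon\sum_{k-\ell\le i<k+\ell}\sigma_i\qquad(\ell\le k\le N-\ell).$$

*Proof.* Write $f=f_{k+1}$ and $u=u_k$. Primes denote values after the collision, and unmarked integrals are against $\lambda K_k$. Since $I_k^{k+1}\le\sigma_k<\infty$, the functions $f$ and $f'$ vanish together almost everywhere. Where they do not vanish, $u$ is finite and antisymmetric.

*Step 1: tails.* We claim that, for $A\ge0$,
$$\int_{|u|>A}|u|\,|f-f'|\le Ce^{-\delta A/8}\sqrt{g_k\sigma_k}+C\sigma_k.\tag{4.5}$$
The region where $|\log(f'/f)|\ge\delta|u|/2$ contributes at most $4\sigma_k/\delta$. Let $\Omega$ be the rest of $\{|u|>A\}$. It is symmetric, so Lemma 7 gives
$$\int_\Omega u^2f=\int_{\Omega\cap\{u>A\}}u^2(f+f')\le2\int_{u>A}u^2e^{\delta u/2}f\le Ce^{-\delta A/4}\,\mathbb Es_k^m .$$
Now (4.2) and (4.4) prove (4.5).

Take $A=0$. Then $\int u^-f=\int u^+f'\le\int u^+f+\int|u||f-f'|<\infty$. Hence $\Psi_k=\frac12\int u(f-f')$, and (a) follows.

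*Step 2: the next energy is nearly Gibbsian.* Let $\ell\ge2$, and take $B=[k-\ell,k+\ell]$ in Lemma 8, with the corresponding $D$ and $\bar f$. Set
$$\hat T=\frac{\eta_{k-\ell}+\dots+\eta_{k-1}}{a\ell},\qquad\tilde f=f_k\cdot\rho_{\hat T}(\eta_{k+1}).$$
We claim that there are numbers $\epsilon_\ell\to0$ such that
$$\int s_k^m|f-\tilde f|\,d\lambda\le\epsilon_\ell g_k+C_\ell(\sqrt{g_kD}+D).\tag{4.6}$$

The map $f_{k+\ell}\mapsto f-\tilde f$ is linear and bounded from $L^1(S_B^m\lambda)$ to $L^1(s_k^m\lambda)$. By Lemma 8, we may therefore replace $f_{k+\ell}$ by $\bar f$.

Under $\bar f$, condition on $\eta_{\le k}$ and on $Y=\eta_{k+1}+\dots+\eta_{k+\ell}$. The conditional law $\chi_Y$ of $\eta_{k+1}$ is that of $Y$ times a Beta$(a,(\ell-1)a)$ variable. By convexity, the left side of (4.6), after the replacement, is at most $\int V\bar f\,d\lambda$, where
$$V=\int(\eta_k+y)^m\,|\chi_Y-\nu_{\hat T}|(dy).$$
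This function is homogeneous of degree $m$ and bounded on $\{S_B=1\}$. So Lemma 8 gives (4.6) with $\epsilon_\ell=\langle V\rangle$.

Under $\nu$, both $Y/(a\ell)$ and $\hat T$ tend to $1$ in probability. Scheffé's lemma then gives $\langle\|\chi_Y-\nu_{\hat T}\|_{TV}\rangle\to0$. By Cauchy–Schwarz, $\epsilon_\ell\le C\langle\|\chi_Y-\nu_{\hat T}\|_{TV}\rangle^{1/2}\to0$.

*Step 3: conclusion.* The collision does not change $\hat T$. Therefore
$$w:=u-\Delta_k/\hat T=\log(\tilde f'/\tilde f).$$
Since $|w|\wedge1\le2|e^w-1|$, we have $(|w|\wedge1)f\le|f-\tilde f|+2|\tilde f-\tilde f'|$. Using symmetry, (4.6), and (4.2) with the constant function $1$, we obtain
$$\int(|w|\wedge1)f\le5\int|f-\tilde f|+2\int|f-f'|\le C(\epsilon_\ell+\ell^{-1})g_k+C_\ell D .$$

For $A\ge1$, let $\tau_k\omega$ be $\Delta_k/\hat T$ truncated at $\pm A$. Then $\omega$ is admissible, and
$$|u-\tau_k\omega|\le|u|\mathbf 1_{|u|>A}+2A(|w|\wedge1).$$
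By (4.5) and (4.2),
$$|\Psi_k-j_k(\omega)|\le C\Big(e^{-\delta A/8}+A\sqrt{\epsilon_\ell+\ell^{-1}}\Big)\sqrt{g_k\sigma_k}+C_{A,\ell}D .$$
Choose $A$ large, and then $\ell$ large. This also makes $\|\omega-\Delta\|$ small. ∎

## 5. Two macroscopic relations

For each $N$, consider laws $\mu^N_t$, $0\le t\le t_1$, as in Section 4. Write
$$[X]=\int_0^{t_1}\frac1N\sum_kX_k(t)\,dt,$$
where the sum runs over sites or bonds as appropriate, and functions of $(t,x)$ are evaluated at $x=k/N$. Assume:

- **(A)** $[g]$ and $[N^2\sigma]$ are bounded in $N$.
- **(B)** $\frac d{dt}\mathbb EF=N^2\sum_i\mathbb EL_iF$ for every bounded $F$ depending on sites in $[2,N-2]$.

**Proposition 10.** *Let $v$ and $\varphi\ge0$ be continuous on $[0,t_1]\times[0,1]$, with $v=0$ at $x=0,1$. Then*
$$\Big[v\,N\Big(\Psi_k-\frac\kappa m(g_k-g_{k+1})\Big)\Big]\longrightarrow0,\tag{5.1}$$
$$\liminf_{N\to\infty}\big[\varphi\,(N^2\sigma-2vN\Psi+\kappa v^2g)\big]\ge0.\tag{5.2}$$

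*Proof.* By (A), (4.4) and Proposition 9(a), both $[N|\Psi|]$ and $[N|g_k-g_{k+1}|]$ are bounded. By uniform approximation, we may therefore assume that $v,\varphi\in C^1$ and that $v$ vanishes near $x=0,1$.

Let $\omega$ be admissible. By Lemma 8 and (A), $M_k(\omega)=\|\omega\|^2g_k+e_k$ with $[|e|]\to0$. Since $\sum_kI_k^{k+r}\le\sum_k\sigma_k$, (4.3) gives
$$\limsup\,[N|j(\omega)|]\le C\|\omega\|,\tag{5.3}$$
with $C$ independent of $\omega$.

Suppose $\omega$ is the resultant of a flow $(\omega_i)$ of admissible forms. Shifting summation indices and using (5.3) gives
$$[vNj(\omega)]=\Big[vN\,\mathbb E\,\tau_k\sum_i\operatorname{div}\omega_i\Big]+O(1/N).$$
For a cycle, the bracket on the right vanishes. For the gradient of an admissible $F$, it equals $N^{-1}[v\,\frac d{dt}\mathbb E\tau_kF]$ by (B). This is $O(1/N)$ after integrating by parts in time.

Combining this with Lemma 6, (5.3) and Proposition 9(b), we obtain, for every admissible $\omega$,
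$$\limsup\big|[vN(\Psi-j(\omega))]\big|\le C\|v\|_\infty\operatorname{dist}(\omega-\Delta,\ \mathcal E\oplus\mathcal Z).\tag{5.4}$$
For $\omega=\kappa\gamma_m$, the right side vanishes by Proposition 5. This is (5.1).

Next, apply (4.3) to $v\omega$ and use the second inequality in (4.1). This gives
$$\liminf\big[\varphi\,(N^2\sigma-2vNj(\omega)+\|\omega\|^2v^2g)\big]\ge0 .$$
Let $\omega\to\omega_*$ and use (5.4) with $\varphi v$ in place of $v$. Since $\omega_*-\Delta\in\mathcal E$ and $\|\omega_*\|^2=\kappa$, we obtain (5.2). ∎

## 6. Proof of Theorem 1

Apply Section 4 to $\mu=\nu_{T_L}\otimes\mu_N\otimes\nu_{T_R}$. Then $g_0=T_L^m$, $g_N=T_R^m$ and $h_0=T_L^{m/2}$.

**Step 1: entropy balance.** Let $\phi$ be a $\mu_N$-a.e. finite function of $\eta_1,\dots,\eta_{N-1}$ such that each $(\nabla_i\phi)^+$ is $Q_i$-integrable. Then each $\nabla_i\phi$ is integrable, and
$$\sum_i\int\nabla_i\phi\,dQ_i=0 .$$
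Indeed, stationarity gives this identity for the truncations of $\phi$. The positive and negative parts of their increments converge monotonically.

Taking $\phi=\eta_k$ shows that $J_N=\int\Delta_i\,dQ_i$ does not depend on $i$. Next take $\phi=\log f_k+\eta_0/T_L$ for $k<N$, and then $\phi=\log f_N+\eta_0/T_L+\eta_N/T_R$. These functions do not depend on the bath energies. Their positive increments are integrable by Lemmas 4 and 7 and the remark following the definition of $I_i^k$. We obtain
$$\Psi_k=\frac{J_N}{T_L}+\sum_{i<k}\sigma_i,\qquad\sum_{i<N}\sigma_i=P_N=J_N\Big(\frac1{T_R}-\frac1{T_L}\Big)<\infty.\tag{6.1}$$

If $T_L=T_R$, then $\mu_N$ is the product Gibbs law and the theorem is trivial. So assume $T_L>T_R$. Then $J_N\ge0$, and $\Psi_k$ is nondecreasing with values in $[J_N/T_L,J_N/T_R]$.

**Step 2: compactness, and the bound $J_N=O(1/N)$.** Consider any sequence of steady states with $N\to\infty$, with $T_L/T_R$ fixed, and with $T_L$ and $NJ_N/T_L$ bounded. By (6.1), $N\sum_k\sigma_k$ is bounded. By (4.4), the linear interpolations of $\sqrt{g_k}$ and $h_k$ are bounded in $H^1(0,1)$. So (A) and (B) hold for these time-independent laws.

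Pass to a subsequence along which the interpolations of $g_k$ and $h_k$ converge uniformly to $g,h\in H^1(0,1)$. By Helly's theorem, we may also assume that $N\Psi_{\lfloor Nx\rfloor}$ converges to a bounded nondecreasing function $\psi$. Since $\sigma_k=\Psi_{k+1}-\Psi_k$, Proposition 10 gives, on $(0,1)$,
$$\psi=-\frac\kappa mg',\qquad d\psi\ge(2v\psi-\kappa v^2g)\,dx\quad\text{for all }v\in C_c(0,1).\tag{6.2}$$

Return to fixed bath temperatures, and suppose $NJ_N\to\infty$ along a subsequence. By scaling, multiplying both temperatures by $c$ multiplies $J_N/T_L$ by $c^m$. Choose $c=c_N\to0$ so that the rescaled chains have $NJ_N/T_L=1$. Their limits satisfy $\psi\ge1$ and $g(0)=g(1)=0$. This contradicts $\psi=-\kappa g'/m$. Hence $NJ_N$ is bounded.

**Step 3: Fourier's law.** Take a subsequence as in Step 2 along which $NJ_N\to J$. Then $J/T_L\le\psi\le J/T_R$. By (6.2), $g$ is Lipschitz and nonincreasing, with boundary values $T_L^m$ and $T_R^m$.

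Put $\Theta=g^{1/m}$ and $v_*=\psi/(\kappa g)=-\Theta'/\Theta$. Letting $v\to v_*$ in $L^2$ in (6.2) gives $d\psi\ge v_*\psi\,dx$. Therefore
$$d(\Theta\psi)=\Theta\,(d\psi-v_*\psi\,dx)\ge0 .$$
But $(\Theta\psi)(0+)\ge J\ge(\Theta\psi)(1-)$. So $\Theta\psi\equiv J$, that is,
$$J=-\kappa\,\Theta^m\Theta' .$$
The boundary values force $\Theta=T$ and determine $J$. Every subsequential limit is thus the same, which proves (a).

**Step 4: the temperature does not fluctuate.** Put $z=m/2$. We show that $h=T^z$. By (6.1) and Step 3,
$$NP_N\to J\Big(\frac1{T_R}-\frac1{T_L}\Big)=\int_0^1\psi v_*\,dx .$$

Let $v,\varphi\in C_c^1(0,1)$, let $\omega$ be admissible, and apply (4.3) to the form $\zeta=v(k/N)\omega+\varphi(k/N)\gamma_z$. The cross term in $M_k(\zeta)$ is the expectation of a function homogeneous of degree $z$. Since $\sum_k\sigma_k\to0$, Lemma 8 gives, uniformly in $k$,
$$M_k(\zeta)\le v^2\|\omega\|^2g_k+2v\varphi\,(\omega,\gamma_z)\,h_k+C\varphi^2+o(1).$$

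Average (4.3) over $k$ and let $N\to\infty$. Then let $\omega\to\omega_*$, using (5.4) and (3.2), and finally let $v\to v_*$ in $L^2$. The result is
$$\int\psi v_*\ \ge\ \int(2\psi v_*-\kappa gv_*^2)-2\int\varphi\Big(\frac{h'}z+v_*h\Big)-C\int\varphi^2 .$$
The first two integrals are equal. Replacing $\varphi$ by $\pm\epsilon\varphi$ and letting $\epsilon\to0$ gives $h'=-zv_*h=zhT'/T$. Since $h(0)=T_L^z$, we conclude that $h=T^z$.

So $g_k-T(k/N)^m$ and $h_k-T(k/N)^z$ tend to $0$ uniformly in $k$, along the full sequence.

**Step 5: local equilibrium.** Enclose the $n$ given sites in an interval $B\subset[0,N]$ of $\ell$ sites. Put $X=S_B/(a\ell)$ and $T=T(k/N)$. Lemma 8 and Step 4 give, uniformly in $k$,
$$\mathbb E(X^z-T^z)^2=T^m\big\langle(X^z-1)^2\big\rangle+o(1).$$
The right side tends to $0$ as $N\to\infty$ and then $\ell\to\infty$. Hence $X-T\to0$ in probability in this double limit.

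On $\{X\ge T_R/2\}$, Lemma 8 shows that the law of $\eta_B$ differs from its shell average by $o(1)$ in total variation. On a shell, the law of $n$ coordinates approaches $\nu_X^{\otimes n}$ in total variation as $\ell\to\infty$. This follows from Scheffé's lemma for the Dirichlet marginals, and it is uniform in $X$ by scaling. Since $T\mapsto\nu_T$ is continuous in total variation, (b) follows. ∎

## 7. Proof of Theorem 2

Write $\dot T,T',T''$ for derivatives in $t$ and $x$, and $T_k=T(t,k/N)$. Let $S$ be the conserved total energy. The entropy inequality gives $\mathbb ES\le CN$, and hence $H(\mu_0^N|\nu)\le CN$.

**Step 1: reduction to bounded densities.** We may assume that, for each $N$, the density $\phi=d\mu_0^N/d\nu$ is bounded above and away from zero.

Indeed, replace $\phi$ by the normalization of $\phi\wedge j+1/j$, and let $j\to\infty$ at fixed $N$. The initial relative entropy converges by dominated convergence. The law at time $t$ converges in total variation, and relative entropy is lower semicontinuous. For a given $t$, it therefore suffices to treat these approximations with $j=j(N)$ large enough.

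Reversibility preserves the bounds on the density. We may therefore differentiate under the integral sign, obtaining
$$\frac d{dt}\mathbb E\log f_k=N^2(\Psi_k-P_k),\qquad\Psi_N:=0.\tag{7.1}$$
For $k=N$, this says that $H(\mu^N_t|\nu)$ decreases at rate $N^2\sum_k\sigma_k$. Together with the energy bound, this proves (A). Condition (B) is the forward equation.

**Step 2: the temperature-weighted entropy.** With $f_{-1}=1$, put
$$H_k=\mathbb E\log\frac{f_k}{f_{k-1}\,\rho_{T_k}(\eta_k)},\qquad\mathcal F_N(t)=\frac1N\sum_{k=0}^NT_kH_k .$$
Each $H_k$ is a conditional relative entropy, so $H_k\ge0$ and $\sum_kH_k=H(\mu_t^N|\nu_t^N)$. Thus $\mathcal F_N$ is comparable to $H(\mu_t^N|\nu_t^N)/N$. By Step 1, it is bounded uniformly in $N$ and $t$.

We have
$$T_kH_k=T_k\big(\mathbb E\log f_k-\mathbb E\log f_{k-1}\big)+\mathbb E\eta_k+aT_k\log T_k .$$
The terms $\mathbb E\eta_k$ add up to a constant. This is why no energy current appears in the time derivative. By (7.1) and summation by parts,
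$$\dot{\mathcal F}_N=-N\sum_{k=0}^{N-1}\big((T_{k+1}-T_k)\Psi_k+T_{k+1}\sigma_k\big)+\frac1N\sum_{k=0}^N\dot T_k\Big(H_k+a-\frac{\mathbb E\eta_k}{T_k}\Big).$$
Integrate up to time $t_1$. Since $[N|\Psi|]$ and $[N^2\sigma]$ are bounded,
$$\mathcal F_N(t_1)\le C\int_0^{t_1}\mathcal F_N\,dt-[T'N\Psi]-[TN^2\sigma]+\big[\dot T(a-\mathbb E\eta/T)\big]+o(1).$$

Apply (5.2) with $\varphi=T$ and $v=-T'/T$. Then apply (5.1) with $v=T'$ and sum by parts, using $T'=0$ at the endpoints. This gives
$$\begin{aligned}-[T'N\Psi]-[TN^2\sigma]&\le[T'N\Psi]+\kappa\big[g\,T'^2/T\big]+o(1)\\&=\kappa\Big[g\Big(\frac{T''}m+\frac{T'^2}T\Big)\Big]+o(1)=\Big[\frac{a\dot T\,g}{mT^m}\Big]+o(1).\end{aligned}$$
The last equality is (1.2), which also gives $\int_0^1\dot T\,dx=0$. Hence
$$\mathcal F_N(t_1)\le C\int_0^{t_1}\mathcal F_N\,dt+[a\dot TR]+o(1),\tag{7.2}$$
where
$$R_k=\frac1m\Big(\frac{g_k}{T_k^m}-1\Big)-\Big(\frac{\mathbb E\eta_k}{aT_k}-1\Big).$$

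**Step 3: the remainder.** Partition $\{0,\dots,N\}$ into intervals $B$ of lengths between $\ell$ and $2\ell$. Put
$$X_B=\frac1{a|B|}\sum_{k\in B}\frac{\eta_k}{T_k},\qquad\Phi(x)=x-1-\frac{x^m-1}m .$$
For fixed $\ell$ and $k\in B$, we have $X_B=(1+o(1))S_B/(a|B|T_k)$ uniformly. Also $\langle(S_B/(a|B|))^m\rangle\to1$ as $\ell\to\infty$.

Lemma 8 with $V=S_B^m$, together with (A), therefore lets us replace $g_k/T_k^m$ by $\mathbb EX_B^m$. The energy bound and continuity let us treat $\dot T$ as constant on each block. Since $0\le\Phi(x)\le x-1-\log x$, we obtain
$$[a\dot TR]\le C\int_0^{t_1}\frac1N\sum_B|B|\,\mathbb E\Phi(X_B)\,dt+\epsilon'_\ell+o(1),$$
where $\epsilon'_\ell\to0$ and $C$ does not depend on $\ell$.

Under $\nu_t^N$, the $X_B$ are independent Gamma variables with mean $1$ and shape $A=a|B|$. By Stirling's formula,
$$\int e^{\frac A2(X_B-1-\log X_B)}\,d\nu_t^N=\Big(\frac{2A}e\Big)^{A/2}\frac{\Gamma(A/2)}{\Gamma(A)}\le C .$$
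The entropy inequality now gives
$$\frac a2\sum_B|B|\,\mathbb E\Phi(X_B)\le H(\mu_t^N|\nu_t^N)+\frac{CN}\ell .$$

Insert these bounds in (7.2). Let $N\to\infty$ and then $\ell\to\infty$. By the reverse Fatou lemma, the bounded function $\mathcal F=\limsup_N\mathcal F_N$ satisfies $\mathcal F(t_1)\le C\int_0^{t_1}\mathcal F\,dt$ for every $t_1\le t_*$. Gronwall's lemma gives $\mathcal F\equiv0$. ∎
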